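\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\title{The finitely generated solvable subgroups of R.~Thompson's group $V$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cc}{\mathfrak{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Wc}{\mathcal{W}_{\mathrm{cyc}}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\maketitle

\begin{abstract}
We classify the finitely generated solvable subgroups of R.~Thompson's group $V$: up to isomorphism, they are exactly the finitely generated subgroups of iterated wreath products of cyclic groups. More generally, a finitely generated subgroup of $V$ satisfies a non-trivial law if and only if it embeds in an iterated wreath product of finite groups and copies of $\Z$. We deduce that a finitely presented subgroup of $V$ satisfying a law is virtually abelian, and that one can decide whether finitely many given elements of $V$ generate a solvable group.
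\end{abstract}

\section{Introduction}

A basic question about any group of transformations is which solvable groups it contains. For R.~Thompson's group $F$ the answer is known, by work of Navas \cite{navas} and Bleak \cite{bleak}. In particular, Bleak's classification shows that the finitely generated solvable subgroups of $F$ are the finitely generated subgroups of the groups $(\cdots(\Z\wr\Z)\wr\cdots)\wr\Z$. These results rest on the order of the interval.

The larger group $V$ preserves no order, and it contains all finite groups and all finitely generated free groups. Here what has been known is a growing list of obstructions; see \cite{BCR} for a survey. R\"over \cite{rover} shows that finitely generated torsion subgroups of $V$ are finite. Lehnert and Schweitzer \cite{LS} show that $V$ has context-free co-word problem, so its polycyclic and Baumslag--Solitar subgroups are virtually abelian by theorems of Holt, Rees, R\"over and Thomas \cite{HRRT}. Corwin \cite{corwin} excludes $\Z\wr\Z^2$.

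More recently, Hyde, Skipper and Zaremsky \cite{HSZ} have shown that the orbits of finitely generated subgroups of $V$ are quasi-trees. Jaspars \cite{jaspars}, and independently Bodart, D'Angeli, Perego and Rodaro \cite{BDPR}, characterise these subgroups as the groups with a faithful context-free action. The latter authors also prove that such a group is virtually abelian or contains a non-abelian free semigroup.

To our knowledge, the problem of determining the finitely generated solvable subgroups of $V$ has remained open. We solve it here, with solvability relaxed to an arbitrary law.

\begin{theorem}\label{thm:law}
Let $G$ be a finitely generated group. Then $G$ embeds in $V$ and satisfies a non-trivial law if and only if $G$ embeds in an iterated wreath product
\[(\cdots((C_1\wr C_2)\wr C_3)\cdots)\wr C_n\]
in which each $C_i$ is finite or infinite cyclic.
\end{theorem}

\begin{theorem}\label{thm:solv}
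A finitely generated group is isomorphic to a solvable subgroup of $V$ if and only if it embeds in such an iterated wreath product with every $C_i$ cyclic.
\end{theorem}

The group $A_5\wr\Z$ shows that the first class contains groups which are not virtually solvable. Finite generation is needed in both statements. Indeed, $\bigoplus_{n\ge1}\Z/n\Z$ embeds in $V$, while the torsion elements of each wreath product above have bounded order. We make no claim about solvable groups with context-free co-word problem in general.

The proof has two further consequences. The first applies, for instance, to every homomorphism from a finitely presented solvable group to $V$.

\begin{corollary}\label{cor:fp}
Let $\Gamma$ be a group of type $FP_2$ with no non-abelian free subgroup. If the image of a homomorphism $\Gamma\to V$ satisfies a non-trivial law, then this image is virtually abelian. In particular, every finitely presented subgroup of $V$ which satisfies a non-trivial law is virtually abelian.
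\end{corollary}

The second extends to $V$ the solvability test that Bleak, Brough and Hermiller \cite{BBH} give for $F$.

\begin{theorem}\label{thm:alg}
There is an algorithm which, given finitely many elements of $V$, decides whether the group they generate satisfies a non-trivial law, and whether it is solvable.
\end{theorem}

Our proof is an induction over orbit closures in Cantor space. After passing to a subgroup of finite index, we show that an infinite orbit falls into blocks indexed by $\Z$, which converge to a finite set of fixed points in both directions. An element with trivial germs at those points acts on only finitely many blocks, and this produces the wreath product.

\subsection{Laws and wreath products}

A group \emph{satisfies a law} if some non-empty reduced word in a free group evaluates to the identity under every substitution of group elements. All our wreath products are standard and restricted, so $A\wr C=(\bigoplus_C A)\rtimes C$.

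\begin{definition}
Let $\W$ be the class of groups which embed in an iterated wreath product as in Theorem~\ref{thm:law}. Let $\Wc$ be the subclass for which all the $C_i$ can be chosen cyclic.
\end{definition}

Recall that an \emph{FC-group} is a group whose conjugacy classes are finite. A group is \emph{poly-FC} if it has a finite subnormal series whose factors are FC-groups. This property passes to subgroups, quotients and extensions.

\begin{lemma}\label{lem:W}
The classes $\W$ and $\Wc$ are closed under subgroups, finite direct products, and the operation $A\mapsto A\wr\Z$. If $N\trianglelefteq G$ has finite index and $N\in\W$, then $G\in\W$; the same holds for $\Wc$ when $G/N$ is solvable. Every group in $\W$ is poly-FC and satisfies a law, and every group in $\Wc$ is solvable.
\end{lemma}

\begin{proof}
Two iterated wreath products both embed in the one, $W$ say, obtained by concatenating their lists of factors. Their direct product then embeds in $W\wr(\Z/2\Z)$. For finite extensions we use the Kaloujnine--Krasner embedding $G\le N\wr(G/N)$, one cyclic quotient at a time in the solvable case. The other closure properties are clear.

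An iterated wreath product has a finite normal series whose factors are restricted direct powers of the $C_i$. Each factor is an FC-group, and is abelian or of finite exponent. Satisfying some law is preserved by extensions, so the last sentence follows.
\end{proof}

\subsection{Cantor space, prefix replacements, and germs}

Let $\cc=\{0,1\}^\omega$. For a finite word $u$, the \emph{cone} $[u]$ is the set of points with prefix $u$, and its \emph{length} is $|u|$. Our actions are on the right. A homeomorphism $g$ is \emph{simple on $[u]$} if there is a word $v$ with $(u\eta)g=v\eta$ for all $\eta\in\cc$. We then say that $g$ \emph{replaces $u$ by $v$}. The group $V$ consists of the homeomorphisms which are simple on all sufficiently long cones.

For a $G$-invariant set $Z$, we write $G|_Z$ for the group of permutations that $G$ induces on $Z$. By continuity, $G|_Z\cong G|_{\ov Z}$.

Suppose $g\in V$ fixes $p$. Then $g$ replaces each long prefix $u$ of $p$ by a prefix $v$ of $p$, and we put $\sigma_p(g)=|v|-|u|$. This does not depend on $u$, and it defines a homomorphism $\sigma_p$ from the stabiliser of $p$ to $\Z$. We will use two immediate facts.
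\begin{itemize}
\item $\sigma_p(g)=0$ if and only if $g$ fixes a neighbourhood of $p$ pointwise.
\item If $\sigma_p(g)>0$, then $Ug\subset U$ for all sufficiently small cones $U$ containing $p$.
\end{itemize}

\subsection{On finite orbits}

We need one substantial result on the dynamics of $V$, from \cite{HM}.

\begin{theorem}[Hurtado, Militon]\label{thm:HM}
A finitely generated subgroup of $V$ has a finite orbit in $\cc$ or contains a non-abelian free subgroup.
\end{theorem}

We use it in the following relative form.

\begin{lemma}\label{lem:finiteorbit}
Let $G\le V$ be finitely generated and satisfy a law. Then every non-empty closed $G$-invariant set $\Lambda\subset\cc$ contains a finite orbit.
\end{lemma}

\begin{proof}
We may take $\Lambda$ minimal. Suppose it is infinite. Its accumulation points form a non-empty closed invariant set, so $\Lambda$ has no isolated points.

Call a word $u$ a \emph{fork} if $[u0]$ and $[u1]$ both meet $\Lambda$. Each $y\in\Lambda$ has infinitely many forks among its prefixes. Let $\theta(y)$ be the sequence of letters of $y$ which immediately follow these forks. Then $\theta:\Lambda\to\cc$ is a homeomorphism. If $[u]$ meets $\Lambda$, then $\theta(u\eta)=u'\theta_u(\eta)$, where the word $u'$ depends only on $u$, and $\theta_u$ is the same construction applied to $\Lambda_u=\{\eta:u\eta\in\Lambda\}$.

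If $g\in G$ replaces $u$ by $v$, then $\Lambda_u=\Lambda_v$, so the conjugate of $g|_\Lambda$ by $\theta$ replaces $u'$ by $v'$. Thus $\theta$ conjugates $G|_\Lambda$ to a finitely generated subgroup of $V$ which satisfies a law and has no finite orbit. This contradicts Theorem~\ref{thm:HM}.
\end{proof}

\section{The Main Results}

\subsection{The groups in $\W$ embed in $V$}

Bleak and Salazar-D\'iaz \cite{BS} show that if $A$ embeds in $V$ and $C$ is finite or infinite cyclic, then $A\wr C$ embeds in $V$. Bennett and Bleak \cite{BB} prove the same for every countable virtually free $C$. By induction, every group in $\W$ embeds in $V$. Together with Lemma~\ref{lem:W}, this gives the ``if'' directions of Theorems~\ref{thm:law} and~\ref{thm:solv}. We now turn to the converses.

\subsection{Orbit closures have finite height}

Let $G\le V$ have a finite symmetric generating set. Fix $D\ge1$ such that each generator is simple on every cone of length at least $D$, and call a cone \emph{short} if its length is less than $D$. The next lemma is an elementary form of the finiteness that underlies the context-free actions of \cite{BDPR,jaspars}.

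\begin{lemma}\label{lem:cones}
\begin{enumerate}
\item[(a)] $G$ acts faithfully on the union of the orbits of the points $w0^\omega$ and $w1^\omega$ with $|w|\le D$.
\item[(b)] Let $X$ be an orbit and let $y\in\ov X\setminus X$. If a closed invariant set $\Lambda$ meets every short cone that $yG$ meets, then $y\in\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a cone \emph{rigid} if every element of $G$ is simple on it. If $[u]$ is not rigid, take a shortest product of generators $s_1\cdots s_n$ which is not simple on $[u]$. Then $s_1\cdots s_{n-1}$ is simple on $[u]$ and carries it to a cone on which $s_n$ is not simple. Hence
\begin{equation}\label{eq:short}
\text{some element of $G$ is simple on $[u]$ and carries it to a short cone.}
\end{equation}

(a) Let $1\ne g\in G$, and let $u$ be a shortest word which $g$ replaces by a different word $v$. Then $u$ is non-empty, and $g$ is not simple on the parent cone of $[u]$. Applying \eqref{eq:short} to that parent, we see that $u0^\omega$ and $u1^\omega$ lie in the listed orbits. If $g$ fixed both points, then $u0^\omega=v0^\omega$ and $u1^\omega=v1^\omega$, which forces $u=v$.

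(b) We claim that an orbit meets a rigid cone $U$ in at most one point. Suppose that $x$ and $xg$ lie in $U$. The cones $U$ and $Ug$ meet, so one contains the other. If the containment were strict, then the sets $Ug^n$ or the sets $Ug^{-n}$, for $n\ge0$, would form an infinite strictly increasing sequence of cones, which is impossible. So $Ug=U$. As $g$ is simple on $U$, it is the identity there, and the claim follows.

Since $y$ is an accumulation point of $X$, no cone containing $y$ is rigid. By \eqref{eq:short}, each such cone has a short translate. This translate meets $yG$, and so meets $\Lambda$. By invariance, every cone containing $y$ meets $\Lambda$, and therefore $y\in\Lambda$.
\end{proof}

Let $Y=\ov X$ be an orbit closure. Any orbit closure properly contained in $Y$ is that of a point of $Y\setminus X$, so by (b) it is determined by the short cones that it meets. There are thus only finitely many of them.

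\begin{definition}
The \emph{height} $\hgt(G,Y)$ is the largest $n$ for which there is a chain $Y_0\subsetneq\dots\subsetneq Y_n=Y$ of $G$-orbit closures. We write $Y'$ for the union of the $G$-orbit closures properly contained in $Y$.
\end{definition}

There are $2^D-1$ short cones, so $\hgt(G,Y)<2^D$. The set $Y'$ is closed and invariant, and $Y\setminus Y'$ is the non-empty set of points whose orbits are dense in $Y$.

\begin{lemma}\label{lem:index}
Let $G_0\trianglelefteq G$ have finite index. If $\ov{yG_0}\subsetneq\ov{zG_0}$, then $\ov{yG}\subsetneq\ov{zG}$.
\end{lemma}

\begin{proof}
The inclusion is clear. Put $A=\ov{yG_0}$ and $B=\ov{zG_0}$. The set $\ov{yG}$ is a finite union of translates of $A$, each closed and $G_0$-invariant. If it contains $z$, then $B\subset Ag\subsetneq Bg$ for some $g\in G$. Hence $B\subsetneq Bg^n$ for every $n\ge1$, which is false when $g^n\in G_0$.
\end{proof}

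\subsection{A law confines orbits}

We need two lemmas which are not particular to $V$. The first adapts an argument of Ab\'ert \cite{abert}, who modifies a substitution one letter at a time to keep a trajectory from closing up. For the one-point compactification of a discrete set, it recovers P.~M.~Neumann's theorem \cite{neumann} that infinite transitive groups of finitary permutations satisfy no law.

\begin{lemma}\label{lem:confine}
Let $M$ act by homeomorphisms on a compact Hausdorff space $Y$, and let $Y'\subsetneq Y$ be closed. Suppose that each element of $M$ fixes some neighbourhood of $Y'$ pointwise. If $M$ satisfies a law, then the closure of some $M$-orbit is disjoint from $Y'$.
\end{lemma}

\begin{proof}
Suppose that every orbit closure meets $Y'$, and let $a_1\cdots a_n$ be a non-empty reduced word. We show that this word is not a law of $M$.

Every minimal closed invariant subset of $Y$ is a single point of $Y'$. So for the diagonal action on $Y^n$, every minimal set lies in $(Y')^n$, and every orbit closure meets $(Y')^n$. By compactness, for each open $O\supset Y'$ there is a finite set $\Phi(O)\subset M$ such that every set of at most $n$ points is carried into $O$ by a member of $\Phi(O)$.

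Fix $x\in Y\setminus Y'$ and put $O_n=Y\setminus\{x\}$. Working downwards, choose open sets $O_j$ with $Y'\subset O_j\subset O_{j+1}$ such that $\Phi(O_{j+1})$ fixes $O_j$ pointwise. For a finite set $A$ and a point $y$, say that $(A,y)$ is \emph{$j$-separated} if some $f\in M$ satisfies $Af\subset O_j$ and $yf=x$. This property is $M$-invariant, and it implies $y\notin A$.

\smallskip
\emph{Claim. If $j<n$, the pair $(A,y)$ is $j$-separated, and $|B|\le n$, then some $c\in M$ fixes $A$ pointwise and makes $(B,yc)$ a $(j+1)$-separated pair.}

Indeed, let $f$ be as in the definition, choose $\varphi\in\Phi(O_{j+1})$ with $Bf\varphi\subset O_{j+1}$, and put $c=f\varphi^{-1}f^{-1}$. Then $c$ fixes $A$ pointwise because $Af\subset O_j$, and $(yc)f\varphi=x$. This proves the claim.
\smallskip

Given a substitution of elements of $M$ for the variables, put $y_0=x$ and $y_i=y_{i-1}a_i$. We show by induction on $j$ that some substitution makes $(\{y_0,\dots,y_{j-1}\},y_j)$ a $j$-separated pair. Any substitution will do for $j=0$.

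Suppose we have one for some $j<n$, and let $g$ be the value of the letter $a_{j+1}$. Apply the claim with
\[A=\{y_0,\dots,y_{j-1}\},\qquad y=y_j,\qquad B=\{y_0,\dots,y_j\}g^{-1}.\]
Now change the value of one variable so that the letter $a_{j+1}$ has value $cg$.

The points $y_0,\dots,y_j$ are unaffected. If $i\le j$ and $a_i=a_{j+1}$, then $y_{i-1}\in A$, so $y_{i-1}cg=y_i$. If $i\le j$ and $a_i=a_{j+1}^{-1}$, then $i<j$ because the word is reduced, so $y_i\in A$ and $y_icg=y_{i-1}$. The next point is now $y_{j+1}=y_jcg$, and $(Bg,y_jcg)$ is $(j+1)$-separated. This completes the induction.

For $j=n$ we obtain $y_n\ne y_0$, so the word is not a law.
\end{proof}

\begin{lemma}\label{lem:FC}
Let $K$ act transitively on a set, and suppose that every finitely generated subgroup of $K$ fixes a point. If $M\trianglelefteq K$ and $K/M$ is poly-FC, then $M$ is transitive.
\end{lemma}

\begin{proof}
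The fixed point hypothesis passes to subgroups. By induction along the series, we may therefore assume that $K/M$ is an FC-group. It acts transitively on the set of $M$-orbits. Each of its conjugacy classes lifts to a finite subset of $K$, and so fixes some $M$-orbit. In a transitive action, a conjugacy class with a common fixed point acts trivially. Hence $K/M$ acts trivially, and there is only one $M$-orbit.
\end{proof}

\subsection{Infinite orbits fall into blocks indexed by $\Z$}

Let $G_0=K\rtimes\langle t\rangle$ be a finitely generated group acting on a set, with $t$ of infinite order. For a point $z$, put $Z=zG_0$ and $Z_n=zKt^n$. The sets $Z_n$ are $K$-orbits and they cover $Z$. Consider the following conditions.
\begin{enumerate}
\item[(B1)] The $Z_n$ are pairwise disjoint. Equivalently, the stabiliser of $z$ lies in $K$.
\item[(B2)] Each element of $K$ moves points in only finitely many of the $Z_n$.
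\end{enumerate}

\begin{lemma}\label{lem:blocks}
If (B1) and (B2) hold, then there is a finitely generated $H\le K$ with $H|_{Z_0}=K|_{Z_0}$, and $G_0|_Z$ embeds in $(H|_{Z_0})\wr\Z$.
\end{lemma}

\begin{proof}
Choose a finite set $Q\subset K$ which generates $G_0$ together with $t$. Then $K$ is generated by the conjugates of $Q$ under powers of $t$. By (B2), only finitely many of these elements move a point of $Z_0$. Let $H$ be the group they generate.

Identify $Z_0\times\Z$ with $Z$ by $(y,n)\mapsto yt^n$. Then $t$ acts as the shift. An element $k\in K$ acts on $Z_0\times\{n\}$ as $t^nkt^{-n}$ acts on $Z_0$, and this action is trivial for all but finitely many $n$. This gives the embedding.
\end{proof}

For the rest of this subsection, let $G\le V$ be finitely generated and satisfy a law, and let $Y$ be an infinite orbit closure. Let $P$ be the union of the finite orbits in $Y$. Then $P\subset Y'$, and $P$ is finite because $Y$ contains only finitely many orbit closures. Let $G_0$ be the pointwise stabiliser of $P$ in $G$, a normal subgroup of finite index. For $p\in P$, put $K_p=G_0\cap\ker\sigma_p$.

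\begin{prop}\label{prop:main}
Suppose that $G|_{Y'}$ is poly-FC. Then there is a $G$-orbit $X$, dense in $Y$, such that the following hold for each $z\in X$ and $Z=zG_0$.
\begin{enumerate}
\item[(i)] The set $P\cap\ov Z$ is non-empty, the subgroup $K=K_p$ is the same for all its points $p$, and $G_0/K\cong\Z$.
\item[(ii)] If $t$ generates $G_0$ modulo $K$, then (B1) and (B2) hold.
\item[(iii)] If $H$ is as in Lemma~\ref{lem:blocks}, then $\hgt(H,\ov{Z_0})<\hgt(G,Y)$.
\end{enumerate}
If $G$ itself is poly-FC, then $X$ may be any orbit dense in $Y$.
\end{prop}

\begin{proof}
Let $L$ be the pointwise stabiliser of $Y'$ in $G$, and let $M\le L$ consist of the elements which fix a neighbourhood of $Y'$ in $\cc$ pointwise. Both are normal in $G$. A commutator of elements of $L$ lies in $\ker\sigma_y$ for every $y\in Y'$, so $L/M$ is abelian. Hence $G/M$ is poly-FC.

By Lemma~\ref{lem:confine}, there is $x\in Y$ with $\ov{xM}\cap Y'=\emptyset$. Put $X=xG$, which is dense in $Y$. If $G$ is poly-FC, we may instead take $M=1$ and let $X$ be any dense orbit.

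Call the points of $(X\cup Y')\setminus P$ \emph{admissible}. They form a $G$-invariant set. In either case, $\ov{zM}\cap P=\emptyset$ for each admissible $z$, because $M$ is normal and fixes $Y'$ pointwise. Also $M\le K_p$ for every $p\in P$. In Steps 1 to 3, we let $z$ be any admissible point and put $Z=zG_0$.

\medskip
\textbf{Step 1: $p\notin\ov{zK_p}$ for each $p\in P$.}
Suppose otherwise. A finitely generated subgroup of $K_p$ fixes a neighbourhood of $p$ pointwise, and so fixes a point of $zK_p$. Lemma~\ref{lem:FC} then gives $zK_p=zM$. But the closure of $zM$ misses $P$, a contradiction.

\medskip
\textbf{Step 2: (i) and (B1).}
Lemma~\ref{lem:finiteorbit}, applied to $G_0$, shows that every non-empty closed $G_0$-invariant subset of $Y$ meets $P$. Take $p\in P\cap\ov Z$. By Step 1 we have $K_p\ne G_0$, so $G_0/K_p\cong\Z$.

Suppose that some $g\in G_0\setminus K_p$ fixes a point of $Z$. The subgroup $\langle g\rangle K_p$ has finite index in $G_0$, so $Z$ is a finite union of $K_p$-orbits. One of these has $p$ in its closure, contrary to Step 1. Thus the stabiliser in $G_0$ of each point of $Z$ lies in $K_p$.

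If also $q\in P\cap\ov Z$, then each element of $K_q$ fixes a point of $Z$ near $q$, so $K_q\le K_p$. By symmetry, $K_q=K_p$. Write $K$ for this subgroup, choose $t$, and define $Z_n$ as above.

\medskip
\textbf{Step 3: the two limit sets.}
For $q\in P\cap\ov Z$ we have $\sigma_q(t)\ne0$. Call $q$ \emph{attracting} if $\sigma_q(t)>0$, and \emph{repelling} otherwise. Put
\[\Lambda^+=\bigcap_{m\ge0}\ov{\bigcup_{n\ge m}Z_n},\qquad
\Lambda^-=\bigcap_{m\ge0}\ov{\bigcup_{n\le-m}Z_n}.\]
These are non-empty closed $G_0$-invariant subsets of $\ov Z$, so each meets $P$.

Let $q$ be repelling. By Step 1, there is a cone $U$ containing $q$ which misses $Z_0$ and satisfies $Ut^{-1}\subset U$. If $y\in U\cap Z_n$ with $n\ge0$, then $yt^{-n}\in U\cap Z_0$, which is impossible. So $\Lambda^+$ contains no repelling point. In the same way, $\Lambda^-$ contains no attracting point.

Both kinds of point therefore occur, and $\Lambda^+$ and $\Lambda^-$ are proper subsets of $\ov Z$. We record the following consequence.
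\begin{quote}
$(\dagger)$ For every admissible $y$, there are $p,q\in P\cap\ov{yG_0}$ such that, on $G_0$, the homomorphisms $\sigma_p$ and $\sigma_q$ are non-zero and are negative multiples of one another.
\end{quote}

\textbf{Step 4: (B2).}
From now on let $z\in X$. Suppose that $y\in\Lambda^+\setminus P$. Then $\ov{yG_0}\subset\Lambda^+\subsetneq\ov Z$, so $y\in Y'$ by Lemma~\ref{lem:index}. Hence $y$ is admissible. The two points given by $(\dagger)$ lie in $\Lambda^+$, and one of them is repelling for $t$. This contradicts Step 3. Thus $\Lambda^+\subset P$, and likewise $\Lambda^-\subset P$.

Put $E=\ov{Z_0}$. By compactness,
\begin{equation}\label{eq:converge}
\text{each neighbourhood of $P\cap\ov Z$ contains $Et^n$ for all large $|n|$.}
\end{equation}
Each element of $K$ fixes such a neighbourhood pointwise, so (B2) holds.

\medskip
\textbf{Step 5: (iii).}
By Steps 1 and 2, $E$ misses $P$. The groups $H$ and $K$ induce the same group on $E$, so they have the same orbits there. For an orbit closure $A=\ov{yK}\subset E$, put $\widehat A=\ov{yG_0}$. This is the closure of $\bigcup_nAt^n$. By \eqref{eq:converge}, it meets $P$ and is contained in $P\cup\bigcup_nAt^n$.

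Let $A\subsetneq B$ be $K$-orbit closures in $E$, with $B=\ov{yK}$, and suppose that $\widehat A=\widehat B$. As $y\notin P$, we have $y\in At^n$ for some $n$. The set $At^n$ is closed and $K$-invariant, so
\[B\subset At^n\subsetneq Bt^n.\]
Then $n\ne0$, and $B\subset Et^{nk}$ for every $k\ge1$. By \eqref{eq:converge} this gives $B\subset P$, a contradiction. Hence $\widehat A\subsetneq\widehat B$.

A chain $A_0\subsetneq\dots\subsetneq A_m=E$ of $H$-orbit closures therefore gives a chain
\[\{p\}\subsetneq\widehat A_0\subsetneq\dots\subsetneq\widehat A_m=\ov Z\]
of $G_0$-orbit closures, for some $p\in P$. Lemma~\ref{lem:index} now shows that $\hgt(G,Y)\ge m+1$.
\end{proof}

\subsection{Finitely generated subgroups of $V$ with a law are in $\W$}

\begin{proof}[Proof of Theorems~\ref{thm:law} and~\ref{thm:solv}]
Let $G\le V$ be finitely generated and satisfy a law. By Lemma~\ref{lem:cones}(a), $G$ embeds in a finite direct product of groups $G|_Y$, with each $Y$ an orbit closure. So it suffices to prove that $G|_Y\in\W$. We do this for all such pairs $(G,Y)$ at once, by induction on $\hgt(G,Y)$. We use Lemma~\ref{lem:W} throughout.

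If $Y$ is finite, then $G|_Y$ is finite. Suppose that $Y$ is infinite. The set $Y'$ is a finite union of orbit closures of smaller height, so $G|_{Y'}\in\W$. In particular $G|_{Y'}$ is poly-FC, and Proposition~\ref{prop:main} applies.

The orbit $X$ is a union of finitely many $G_0$-orbits $Z$. For each of them, $G_0|_Z$ embeds in $(H|_{Z_0})\wr\Z$, where $H\le G$ is finitely generated and $Z_0$ is an $H$-orbit. By (iii) and induction, $H|_{Z_0}\in\W$. Hence each $G_0|_Z$ lies in $\W$, and so does $G_0|_Y\cong G_0|_X$. This is a normal subgroup of finite index in $G|_Y$, so $G|_Y\in\W$.

If $G$ is solvable, then so are all the subgroups and finite quotients in this argument. The same induction then gives $G\in\Wc$.
\end{proof}

For Corollary~\ref{cor:fp} we use a theorem of Bieri and Strebel \cite{BiS}. Suppose that $N\rtimes\langle s\rangle$, with $s$ of infinite order, has type $FP_2$ and no non-abelian free subgroup. Then, after possibly inverting $s$, there is a finitely generated $B\le N$ with $s^{-1}Bs\le B$ and $N=\bigcup_ns^nBs^{-n}$.

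\begin{proof}[Proof of Corollary~\ref{cor:fp}]
Let $G$ be the image of $\Gamma$. It is poly-FC by Theorem~\ref{thm:law}, so Proposition~\ref{prop:main} applies to each infinite orbit closure $Y$. The preimage of $G_0$ has finite index in $\Gamma$, so it has type $FP_2$. Write it as $N\rtimes\langle s\rangle$, where $N$ is the preimage of $K$ and $s$ is a lift of $t$, and take $B$ as above.

Let $I$ be the set of $n$ for which $B$ moves a point of $Z_n$. It is finite by (B2). The inclusion $s^{-1}Bs\le B$ gives $I+1\subset I$ or $I-1\subset I$, so $I$ is empty. Thus $K$ acts trivially on $Z$, and $G_0|_Z$ is cyclic. It follows that $G|_Y$ is virtually abelian. By Lemma~\ref{lem:cones}(a), so is $G$.
\end{proof}

\subsection{Solvability is decidable}

We follow a point under a word in the generators by keeping its address on a stack, as in \cite{LS,BB}. We use three standard facts, each of them effective.
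\begin{itemize}
\item The words reachable from a regular language by a finite set of prefix rewriting rules form a regular language \cite{buchi,caucal}.
\item The $\omega$-regular subsets of $\cc$ are closed under Boolean operations and topological closure. One can decide whether such a set is finite, and if so list its points, which are eventually periodic \cite{PP}.
\item The letter counts of the words of a context-free language form a semilinear set \cite{parikh}. So for a homomorphism from the free monoid to $\Z$, one can decide whether the image of the language is finite, and if so list it.
\end{itemize}

\begin{lemma}\label{lem:effective}
Suppose we are given a finite generating set of $G\le V$ and an eventually periodic point $x$. Put $X=xG$.
\begin{enumerate}
\item[(a)] The set $X$, and the set $[w]G$ for each word $w$, are effectively $\omega$-regular.
\item[(b)] For each $\omega$-regular $A\subset\cc$, the words in the generators which carry $x$ into $A$ form an effectively context-free language.
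\item[(c)] If $X$ is infinite, one can compute the union $P$ of the finite orbits in $\ov X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x=uv^\omega$, and let the stack $w\#$ stand for $wv^\omega$. Each generator and each inverse gives a rule for every prefix of length $D$. Add the silent rules $w\#\to wv\#$ for $|w|<D$. The stacks reachable from $u\#$ form a regular set $R\#$, and $X=Rv^\omega$. Similarly $[w]G=R'\{0,1\}^\omega$, where $R'$ is the set of words reachable from $w\{0,1\}^*$. This proves (a).

For (b), run these rules as a pushdown automaton. When the input ends, test the stack against the regular language $\{w\#:wv^\omega\in A\}$.

For (c), consider for each set $\Sigma$ of short cones the invariant $\omega$-regular set
\[\Lambda_\Sigma=(\ov X\setminus X)\setminus\bigcup_{U\in\Sigma}UG.\]
If $\Lambda_\Sigma$ is finite, it lies in $P$. Conversely, let $\Lambda\subset\ov X$ be a finite orbit and let $\Sigma$ consist of the short cones which miss $\Lambda$. Then $\Lambda_\Sigma=\Lambda$ by Lemma~\ref{lem:cones}(b). So $P$ is the union of those $\Lambda_\Sigma$ which are finite.
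\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We describe a recursive test on pairs $(G,x)$, with $x$ eventually periodic.

If $X=xG$ is finite, record the finite group $G|_X$ and stop. Otherwise compute $P$, generators of its pointwise stabiliser $G_0$, and coset representatives $g_i$ for $G_0$ in $G$. Record the finite group $G/G_0$. Then do the following for each $z=xg_i$.
\begin{enumerate}
\item Choose $p\in P\cap\ov{zG_0}$. Fail if there is no such point, or if $\sigma_p$ vanishes on $G_0$. Otherwise put $K=K_p$, and compute $t$ and a set $Q$ as in the proof of Lemma~\ref{lem:blocks}.
\item Check that $\sigma_p$ vanishes on the language of words in the generators of $G_0$ which fix $z$, and fail if it does not. This is (B1).
\item For each $q\in Q$, check that $\sigma_p$ takes finitely many values on the language of words which carry $z$ to a point moved by $q$, and fail if it does not. Since the conjugates of $Q$ generate $K$, this is (B2).
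\item From these finite sets of values, compute the generators of $H$ in Lemma~\ref{lem:blocks}. Run the test on $(H,z)$.
\end{enumerate}
The fixed set of an element of $V$ is a computable finite union of cones and eventually periodic points. So each step is effective by Lemma~\ref{lem:effective}.

Given the input group $G$, run the test on each point listed in Lemma~\ref{lem:cones}(a). Also fail if the depth of the recursion exceeds $2^D$, where $D$ is the constant for the input generators. This procedure always halts.

If $G$ satisfies a law, then $G$ and its subgroups are poly-FC by Theorem~\ref{thm:law}. By Proposition~\ref{prop:main}, every check succeeds and the height drops at each recursive call. So the procedure does not fail. Conversely, if it does not fail, then Lemmas~\ref{lem:W}, \ref{lem:cones}(a) and~\ref{lem:blocks} show that $G\in\W$, so $G$ satisfies a law.

In that case, each recorded finite group is a quotient of a subgroup of $G$, and so is solvable if $G$ is. If they are all solvable, the same lemmas give $G\in\Wc$. Thus $G$ is solvable exactly when the procedure does not fail and every recorded group is solvable.
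\end{proof}

\end{document}
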